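# Propagation of singularities for waves in subanalytic media

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a propagation theorem for the $C^\infty$ singularities of acoustic and elastic waves when the domain and the discontinuities of the coefficients are arbitrary globally subanalytic sets. Cusps, cracks, tangent interfaces and junctions are allowed, in every dimension. Singularities travel along rays that obey the laws of Snell and Keller at every stratum. The theorem also holds for Colombeau solutions, with no slow scale condition on the regularization. The proof rests on a new geometric result: every globally subanalytic set is a finite union of orbits of a bi-Lipschitz action of $\mathbb R^n$ that is analytic in the Lipschitz norm.

## 1. Introduction

### 1.1 The problem and earlier work

Hörmann, Oberguggenberger and Pilipović [HOP] proved microlocal hypoellipticity for operators with generalized coefficients. Their motivating example is the acoustic equation with discontinuous density and sound speed. For this equation their theorem gives no information over the singularities of the coefficients or on the characteristic set. It therefore leaves open how singularities travel through such a medium.

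The expected answer is given by Snell's law and Keller's law of diffraction [K]: momentum tangent to an interface or edge is conserved. The main rigorous results are the following.

- Smooth boundaries were treated by Melrose and Sjöstrand [MS] and, for systems, by Ivrii [I]. For smooth interfaces see [Mi, SUV], and for conormal singularities of the metric see [HUV].
- Lebeau [L] proved propagation of *analytic* singularities for the scalar equation with an analytic metric, in domains with suitably stratified boundary.
- Vasy [V] proved the $C^\infty$ theorem on manifolds with corners, and expected it to extend to iterated edge structures. Cones and edges are treated in [CT, MW, MVW, Hi].
- In the Colombeau setting, the general propagation results require $\mathcal G^\infty$ coefficients; see [GH] and the survey in [DO]. Deguchi and Oberguggenberger [DO] treated a spatial jump in one dimension.

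To my knowledge, no $C^\infty$ propagation theorem was available for general cusps, for general junctions of interfaces, or for singular geometry without a prescribed local model. We prove one for all subanalytic media.

### 1.2 Setting

Let $\Omega\subset\mathbb R^n$ be open and $D=-i\partial$. Let $\mathcal H$ be $H^1_0(\Omega;\mathbb C^N)$ for the Dirichlet condition, or $H^1(\Omega;\mathbb C^N)$ for the natural boundary condition. Consider
$$P=\rho(x)\partial_t^2-\sum_{j,k}\partial_j a^{jk}(x)\partial_k .$$
The matrices $\rho$ and $a=(a^{jk})$, of sizes $N$ and $nN$, are bounded and Hermitian. We assume
$$\rho\ge c>0,\qquad \langle aDv,Dv\rangle\ge c\|Dv\|^2-C\|v\|^2\quad(v\in\mathcal H).\tag{1.1}$$
This includes acoustics in any domain, and anisotropic elasticity whenever Korn's inequality holds on $\mathcal H$.

Write $(\rho,a)(x)=A(x,f(x))$. Here $A$ is smooth and independent of $x$ for large $|x|$, and $f:\mathbb R^n\to\mathbb R^q$ is a bounded Borel map with $1_\Omega$ among its components. Every bounded measurable medium has this form.

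The medium is **subanalytic** if $f$ is globally subanalytic. We do not assume that $f$ is continuous. The basic example is a finite partition of $\mathbb R^n$ into globally subanalytic sets, with the restriction of an arbitrary smooth material on each piece. Semialgebraic sets, bounded subanalytic sets and their complements are all allowed.

Let $\mathcal R\subset\Omega$ be the open set where $f$ is smooth. A **symmetry field** is a field $W\in C_c^\infty(\mathbb R^n;\mathbb R^n)$ such that $f(e^{rW}x)-f(x)$ is smooth in $(r,x)$. Examples are fields supported in $\mathcal R$ and, in the basic example, fields whose flow preserves the pieces.

A **solution** is a function $u\in L^2_{\rm loc}(\mathbb R;\mathcal H)\cap H^1_{\rm loc}(\mathbb R;L^2)$ that satisfies $Pu=g$ in the variational sense, with $g\in C^\infty(\mathbb R^{1+n})$. A point of $\mathbb R\times\overline\Omega$ lies outside $\operatorname{sing}u$ if it has a neighborhood $I\times O$ with $u\in C^\infty(I;H^1(O\cap\Omega))$.

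### 1.3 Results

A **ray** consists of a sign $\tau=\pm1$, a Lipschitz curve $x:\mathbb R\to\overline\Omega$ and a bounded function $\xi:\mathbb R\to\mathbb R^n$, subject to a differential inclusion defined in §3. The inclusion does not involve $u$.

**Theorem A.** *Let the medium be subanalytic. There is a finite partition of $\mathbb R^n$ into connected analytic submanifolds, called strata, which depends only on $f$ and for which the following holds.*

*(a) For every solution $u$, every point $(t_0,x_0)\in\operatorname{sing}u$ lies on a ray such that*
$$(t,x(t))\in\operatorname{sing}u\ \text{ for all }t,\qquad (t,x(t),\tau,\xi(t))\in WF(u)\ \text{ whenever }x(t)\in\mathcal R .$$
*If $x_0\in\mathcal R$, any covector of $WF(u)$ at $(t_0,x_0)$, normalized by $|\tau|=1$, can be prescribed as $(\tau,\xi(t_0))$.*

*(b) In $\mathcal R$, every ray satisfies*
$$p(x,\xi)=1,\qquad (\dot x,\dot\xi)=-\tfrac\tau2H_p,$$
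*where $p$ is an eigenvalue of $\rho^{-1}\sum a^{jk}\xi_j\xi_k$. For systems, the second equation is asserted where $p$ has locally constant multiplicity.*

*(c) (Snell–Keller law.) Fix a ray and a time $t_1$. Let $E$ be spanned by the tangent space of the stratum at $x(t_1)$ and the values there of all symmetry fields. Then*
$$(\xi(t)-\xi(t_1))|_E=O(|t-t_1|).$$

The stratification is not canonical. The symmetry fields in (c) ensure that superfluous strata create no diffraction on a smooth interface or a regular edge.

Section 6 makes the rays explicit for scalar obstacles, conic vertices, polyhedral junctions and planar cusps. For domains with corners they are Lebeau's generalized broken bicharacteristics.

For the Colombeau version, let $\Omega=\mathbb R^n$. Fix a real $\varphi\in\mathcal S$ with integral one, and a scale $r_\varepsilon\to0$ with $r_\varepsilon\ge\varepsilon^C$. Put
$$f_\varepsilon=f*r_\varepsilon^{-n}\varphi(\cdot/r_\varepsilon),\qquad(\rho_\varepsilon,a_\varepsilon)=A(x,f_\varepsilon).$$
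Assume these matrices are Hermitian and satisfy (1.1) uniformly, as in the acoustic example of [HOP]. We use the notation $\mathcal G,\mathcal G^\infty,WF_g$ of [HOP]. A point now lies outside $\operatorname{sing}u$ if, on some neighborhood, $\|\partial_t^ku_\varepsilon\|_{H^1}=O(\varepsilon^{-M})$ for all $k$, with $M$ independent of $k$.

**Theorem B.** *If $f$ is globally subanalytic, Theorem A holds for every $u\in\mathcal G(\mathbb R^{1+n})^N$ with $Pu\in\mathcal G^\infty$, with $WF_g$ in place of $WF$.*

The geometric input is the following. Here $\mathrm{Lip}$ is the Banach space of Lipschitz maps $\mathbb R^n\to\mathbb R^n$.

**Theorem C.** *Let $g_1,\dots,g_q$ be globally subanalytic functions on $\mathbb R^n$. There is an action $s\mapsto\Phi_s$ of the group $\mathbb R^n$ on $\mathbb R^n$ by bi-Lipschitz homeomorphisms such that:*

1. *The map $s\mapsto\Phi_s\in\mathrm{Lip}$ is analytic near $0$.*
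2. *For small $s$, $g_i\circ\Phi_s=e_i(\cdot,s)g_i$, where $e_i(\cdot,0)=1$ and $s\mapsto e_i(\cdot,s)$ is analytic in the supremum norm.*
3. *There are finitely many orbits. Each is an embedded analytic submanifold, whose tangent spaces are spanned by the Lipschitz fields $V_k=\partial_{s_k}\Phi_s|_{s=0}$.*

Bi-Lipschitz trivializations along strata are due to Mostowski, Parusiński and Valette [Mo, P, Va1]. Topological trivializations that are analytic in the parameter were constructed by Parusiński and Paunescu in their solution of Whitney's fibering conjecture [PP]. Theorem C gives both properties at once, and the wave equation needs both.

Theorem A allows a ray to remain in a lower-dimensional stratum. In this generality that cannot be excluded, even at an isolated singular point of a scalar medium.

**Theorem D.** *There is a bounded, uniformly positive, real symmetric matrix $a$ on $\mathbb R^4$, with rational entries analytic outside $0$, such that $\partial_t^2u=\operatorname{div}(a\nabla u)$ has a finite energy solution with $\operatorname{sing}u=\mathbb R\times\{0\}$.*

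We do not recover two refinements known in special geometries: the absence of creeping at diffractive points [MS], and the extra regularity of diffracted waves [MW, MVW]. We also leave open whether singularities can linger at a general subanalytic obstacle in a smooth scalar medium when $n\ge3$.

**Method.** We study $u(t,\Phi_s(x))$ as a function of $(t,s)$ with values in $\mathcal H$, and microlocalize only in $(t,s)$. The coefficients are smooth in these variables, so the ordinary calculus applies. Tangential deformations appear in [L], commutators at the level of quadratic forms in [V], and propagation along convex sets of velocities in [I].

## 2. Proof of Theorem C

"Definable" means globally subanalytic, that is, definable in the o-minimal structure $\mathbb R_{\rm an}$. We use four published results.

**(F1) Regular systems of hypersurfaces** [Va1, Va2]. Let $Y\subset\mathbb R^n$ be definable with empty interior. There are definable hypersurfaces $H_1,\dots,H_b$ covering $Y$, unit vectors $\lambda_1,\dots,\lambda_b$, and closed sets $E_1\subset\dots\subset E_b$ with the following property. For $\lambda=\lambda_j$, and also for $\lambda=\lambda_{j-1}$ if $j>1$, $H_j$ is the graph in direction $\lambda$ of a Lipschitz function on $\lambda^\perp$, and $E_j$ is the closed region below that graph.

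**(F2) Sizes of functions** [Va1, Va2]. For a definable function $g$ there is a finite definable partition of $\{g\ne0\}$ such that, on each piece, $|g|$ is comparable to a finite product of powers of distances to definable sets.

**(F3) Terms** [DMM, Corollary 2.15]. On each piece of some finite definable partition, a definable function is given by a term. Terms are built from constants and coordinates by sums, products, reciprocals, roots and restricted analytic functions. A restricted analytic function is analytic near a closed cube and is set to zero outside the cube. Reciprocals of zero and roots of negative numbers are set to zero.

**(F4) Cartwright's theorem** [Ha, Chapter 2]. If $F=\sum c_js^j$ is holomorphic on the unit disc and takes each value at most $k$ times, then
$$|F(s)|\le C_k(1-|s|)^{-2k}\max_{j\le k}|c_j|.$$

Call $F(p,s)$ **uniform** if its restriction to small real $s$ extends to a definable function that is holomorphic in $s$ on a polydisc $|s|_\infty<\eta$, with $\eta$ independent of $p$. The next lemma is a Bernstein inequality of the kind studied in [RY].

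**Lemma 2.1.** *For such an $F$ there is a constant $C$, independent of $p$, with*
$$\sup_{s\in\mathbb C^n,\ |s|_\infty\le\eta/2}|F(p,s)|\le C\sup_{s\in\mathbb R^n,\ |s|_\infty<\eta}|F(p,s)|.$$

*Proof.* First let $s$ be one variable. By o-minimality there is $k$ such that each nonconstant $F(p,\cdot)$ takes every value at most $k$ times. Normalize these functions by $\max_{j\le k}|c_j|=1$. By (F4) they form a locally bounded family, and no limit of this family is zero. Their suprema on the real interval are therefore bounded below. For several variables, apply this to one variable at a time. ∎

We prove Theorem C by induction on $n$, together with the assertion that $\Phi_s(x)$ and the $g_i(\Phi_s(x))$ are uniform. The case $n=0$ is trivial.

**Step 1.** *Given finitely many definable sets, there is a uniform action that satisfies 1 and 3 and preserves each set.*

Apply (F1) to the union of the boundaries of the sets. Let $\gamma_1:\mathbb R^{n-1}\to H_1$ be a graph parametrization. Define
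$$\gamma_{j+1}(y)=\gamma_j(y)+\Delta_j(y)\lambda_j\in H_{j+1}.$$
Each $\Delta_j\ge0$ is Lipschitz and definable. Each $\gamma_j$ is a bi-Lipschitz parametrization of $H_j$, and
$$K_j(y,r)=\gamma_j(y)+r\lambda_j$$
is a bi-Lipschitz map of $\mathbb R^n$ onto itself.

Let $\Gamma_y$ be the broken line through $\gamma_1(y),\dots,\gamma_b(y)$, extended by half-lines in the directions $-\lambda_1$ and $\lambda_b$. The $j$th segments fill the slab $E_{j+1}\setminus\operatorname{int}E_j$. A point common to two slabs lies on all the intermediate hypersurfaces, with the same parameter $y$. Hence the lines $\Gamma_y$ partition $\mathbb R^n$.

The open segments and open half-lines of $\Gamma_y$ miss every $H_j$. So each of them, and each vertex, is either contained in or disjoint from each given set. This information is recorded by finitely many definable $\{0,1\}$-valued functions of $y$.

Apply the induction hypothesis to these functions, the $\Delta_j$ and the components of the $\gamma_j$. We obtain an action $\Phi^\flat$ of $\mathbb R^{n-1}$. By property 2 and the group law, it preserves the $\{0,1\}$-valued functions and the sets $\{\Delta_j=0\}$.

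For $s=(s',s_n)$ put $\tilde y=\Phi^\flat_{s'}(y)$. On the $j$th slab define
$$\Phi_s\big(K_j(y,\theta\Delta_j(y))\big)=K_j\big(\tilde y,M(\theta)\Delta_j(\tilde y)\big),\qquad M(\theta)=\frac{e^{s_n}\theta}{1-\theta+e^{s_n}\theta},\quad 0\le\theta\le1 .$$
On the two half-lines use $K_j(y,r)\mapsto K_j(\tilde y,e^{s_n}r)$, with $j=1,b$. These definitions agree at the vertices. They give a uniform group action that preserves the given sets.

We check that $\Phi_s$ is Lipschitz, uniformly for small real $s$. Take two points of a slab, with coordinates $(y_i,r_i)$, $i=1,2$. Write $d_i=\Delta_j(y_i)$, $\tilde d_i=\Delta_j(\tilde y_i)$ and $r_i=\theta_id_i$. Since $\tilde d_1\le Cd_1$,
$$
\begin{aligned}
|\tilde d_1M(\theta_1)-\tilde d_2M(\theta_2)|
&\le|\tilde d_1-\tilde d_2|+Cd_1|\theta_1-\theta_2|\\
&\le|\tilde d_1-\tilde d_2|+C|r_1-r_2|+C|d_1-d_2|\\
&\le C(|y_1-y_2|+|r_1-r_2|).
\end{aligned}
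$$
The two end regions are immediate. A map that is Lipschitz on each member of a finite closed cover of $\mathbb R^n$ is Lipschitz. The inverse of $\Phi_s$ is $\Phi_{-s}$, so $\Phi_s$ is bi-Lipschitz.

Apply Lemma 2.1 to $(\Phi_s(x)-\Phi_s(x'))/|x-x'|$. The holomorphic extension of $\Phi_s$ is thus bounded in $\mathrm{Lip}$, and Cauchy's estimates give property 1.

Let $S'$ be an orbit of $\Phi^\flat$. The functions $\gamma_j,\Delta_j$ are analytic on $S'$, because their compositions with the analytic submersions $s'\mapsto\Phi^\flat_{s'}(y)$ are analytic near $0$. The orbits of $\Phi$ over $S'$ are the sets $\gamma_j(S')$, the nonempty open bands between them, and the two end bands. Each is parametrized by a restriction of some $K_j$. This restriction is analytic and bi-Lipschitz, hence an embedding. In these coordinates the orbit maps are submersions. This proves property 3.

**Step 2.** *A suitable choice of sets gives property 2.*

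Represent the $g_i$ piecewise by terms, using (F3). Let $\mathcal T$ be the finite set of all their subterms. Apply Step 1 to:

- the pieces in (F3);
- the sign sets of each $g\in\mathcal T$;
- the sets where the arguments of each restricted analytic function lie in its cube;
- all the pieces and sets supplied by (F2) for each $g\in\mathcal T$.

A bi-Lipschitz homeomorphism changes the distance to an invariant set by a bounded factor. Hence
$$|g\circ\Phi_s|\le C|g|\qquad(g\in\mathcal T,\ s\text{ small and real}).$$
If $g\circ\Phi_s$ is uniform, Lemma 2.1 and Cauchy's estimates improve this to
$$|g(\Phi_sx)-g(x)|\le C|s|\,|g(x)|\qquad(s\text{ small and complex}),\tag{2.1}$$
where the left side refers to the holomorphic extension.

Uniformity now follows by induction on the term. It holds for constants and coordinates, and it passes to sums and products. It passes to reciprocals and roots by (2.1), because the sign sets are invariant.

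For a restricted analytic function, membership of the arguments in the cube is invariant. When they lie in the cube, (2.1) keeps their extensions in a small complex neighborhood of it. There the function is holomorphic and definable.

So (2.1) holds for all $g\in\mathcal T$. Since the pieces are invariant, it holds for the $g_i$. This gives property 2 and completes the induction. ∎

## 3. Motions and rays

From now on $f$ need only be bounded and Borel.

A **motion** is a family $\Phi_s$, with $s$ near $0$ in $\mathbb R^m$ and $\Phi_0=\mathrm{id}$, such that $s\mapsto\Phi_s\in\mathrm{Lip}$ is smooth and $s\mapsto f\circ\Phi_s$ is smooth in the supremum norm. Its **generators** are $V_k=\partial_{s_k}\Phi_s|_{s=0}$. No group law is required.

For small $s$, the map $\Phi_s$ is bi-Lipschitz and preserves $\Omega$, so pullback by it preserves $\mathcal H$. Theorem C supplies a motion for every subanalytic medium. If $W_1,\dots,W_l$ are symmetry fields, then
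$$e^{r_1W_1}\circ\dots\circ e^{r_lW_l}\circ\Phi_s\tag{3.1}$$
is again a motion, with generators $W_j$ and $V_k$.

Let $\Phi_s'$ be the Jacobian matrix and $J_s=\det\Phi_s'$. Put
$$\rho_s=J_s\,\rho\circ\Phi_s,\qquad a_s=J_s(\Phi_s')^{-1}(a\circ\Phi_s)(\Phi_s')^{-T},\qquad V_{k,s}=(\Phi_s')^{-1}\partial_{s_k}\Phi_s .$$
The first two are smooth in $s$ with values in $L^\infty$, and the third with values in $L^\infty_{\rm loc}$.

Precompose the parameter with a smooth map that has small range and is the identity near $0$. We may then assume that $s$ ranges over $\mathbb R^m$, that all $s$-derivatives of $\rho_s,a_s$ are bounded, and that (1.1) holds uniformly in $s$.

The phase space is
$$Z=\{z=(x,t,s,\tau,\sigma):\ \sigma\in\mathbb R^m,\ (\tau,\sigma)\ne0\}.$$
Fix $z\in Z$. For $h>0$, $s'\in\mathbb R^m$ and $v,v'\in\mathcal H$, set $\|v\|_h^2=\|v\|^2+\|hDv\|^2$ and
$$Q_{s'}(v,v')=\langle a_{s'}hDv,hDv'\rangle-\tau^2\langle\rho_{s'}v,v'\rangle,$$
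$$d(v)=\sup_{\|v'\|_h\le1}|Q_{s'}(v,v')|+\sum_k\|(V_{k,s'}\cdot hD-\sigma_k)v\| .$$

A **$\delta$-mode** at $z$ is a triple $(h,s',v)$ such that
$$h\le\delta,\quad|s'-s|\le\delta,\quad\operatorname{supp}v\subset\overline B(x,\delta),\quad\langle\rho_{s'}v,v\rangle=1,\quad d(v)\le\delta .$$
A **mode sequence** is a sequence of $\delta$-modes with $\delta\to0$. After renormalizing, we can always take $s'=s$ in a mode sequence. By (1.1),
$$c\|hDv\|^2\le C(\tau^2+h^2)\|v\|^2+d(v)\|v\|_h.\tag{3.2}$$
Thus $\limsup\|hDv\|\le C|\tau|$ along a mode sequence. Since $(\tau,\sigma)\neq0$, mode sequences exist only when $\tau\ne0$.

If a mode sequence exists at a point with $s=0$, any limit point $\xi$ of $\operatorname{Re}\langle hDv,v\rangle/\|v\|^2$ satisfies
$$\sigma_k=\xi\cdot V_k(x),\qquad|\xi|\le C|\tau|.\tag{3.3}$$
This constant does not depend on the motion.

The **velocity** of a mode is the vector with components
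$$\dot t=1,\quad\dot s=0,\quad\dot\tau=0,\quad\dot x_j=-\frac1\tau\operatorname{Re}\langle(a_{s'}hDv)_j,v\rangle,\quad\dot\sigma_k=\frac1{2\tau}(\partial_{s_k}Q)_{s'}(v,v).\tag{3.4}$$
Let $\mathcal F_\delta(z)$ be the closed convex hull of the velocities of $\delta$-modes, and let $\mathcal F(z)=\bigcap_\delta\mathcal F_\delta(z)$. Put $\mathcal F(z)=\emptyset$ if $\tau=0$. Equivalently, $\mathcal F(z)$ is the convex hull of the limits of velocities along mode sequences.

The set $\mathcal F(z)$ is compact, convex and bounded by $C(1+|\tau|)$. The graph of $\mathcal F$ is closed, because a $\delta$-mode at a point within distance $\delta$ of $z$ is a $C\delta$-mode at $z$. A **trajectory** is a Lipschitz curve $z(t)$ with $\dot z\in\mathcal F(z)$ almost everywhere. By convexity and the closed graph, locally uniform limits of trajectories are trajectories.

**Definition.** A **ray** for $\Phi$ is a triple $(\tau,x(\cdot),\xi(\cdot))$, with $|\tau|=1$ and $\xi$ bounded, that has the following property. For every motion (3.1), the curve $(x(t),t,0,\tau,\sigma(t))$ is a trajectory, where $\sigma(t)$ lists the pairings of $\xi(t)$ with the generators at $x(t)$.

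The rays in Theorem A are those of the action given by Theorem C for the components of $f$. The strata are its orbits.

**Theorem 3.1.** *Statements (a) and (b) of Theorem A hold for every bounded measurable medium and every motion. Statement (c) holds with $E$ spanned by the generators and the symmetry fields at $x(t_1)$.*

Theorem A follows from Theorems C and 3.1. Theorem 3.1 also covers layered media that are merely measurable in some variables and uniformly smooth in the others.

## 4. Propagation along trajectories

Put
$$U(t,s,x)=u(t,\Phi_sx),\quad w=(t,s),\quad\mathcal D=(hD_t,hD_x),\quad\mathbf U=(U,\mathcal DU),\quad G=\operatorname{diag}(-\rho_s,a_s).$$
Norms and inner products now include integration in $w$, unless $w$ is fixed. The change of variables and the chain rule give
$$\langle G\mathcal DU,\mathcal Dv'\rangle=h^2\langle J_s\,g\circ\Phi_s,v'\rangle,\qquad hD_{s_k}U=V_{k,s}\cdot hD_xU.\tag{4.1}$$

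For a symbol $b$ on $Z$, let $\operatorname{Op}(b)=b(x,w,hD_w)$ be its left semiclassical quantization in $w$ [Z]. The variable $x$ is only a parameter. We cut kernels off near the diagonal, which changes them by $O(h^\infty)$. Define the regularity function
$$\mu(z)=\sup\{r:\ \|\operatorname{Op}(e)\mathbf U\|=O(h^r)\text{ for some }e\in C_c^\infty(Z)\text{ equal to }1\text{ near }z\}.$$
It is lower semicontinuous and locally bounded below.

For Theorem B we also allow $u,g,\rho,a$ to depend on $\varepsilon$. The pair $(\varepsilon,h)$ then ranges over a set on which $\varepsilon\to0$ as $h\to0$, and a $\delta$-mode may use any $\varepsilon\le\delta$. This section uses only three facts:

- the bounds on $G$ and its $s$-derivatives, including (1.1), are uniform;
- $\mathbf U$ is locally $O(h^{-M})$ in $L^2$ for some $M$;
- $\operatorname{Op}(e)(J_s\,g\circ\Phi_s)=O(h^\infty)$ for all $e\in C_c^\infty(Z)$.

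**Lemma 4.1.** *Let $\phi$ be smooth and real. If $\mu-\phi$ has a finite local minimum at $z_0$, there is $\nu\in\mathcal F(z_0)$ with $d\phi(z_0)\nu=0$.*

*Proof.* Subtract $|z-z_0|^2$ from $\phi$ and add a constant. Then $\mu(z_0)=\phi(z_0)$, and $\mu>\phi$ elsewhere on a closed ball about $z_0$ of arbitrarily small radius $\delta$. Choose $\chi$ supported in this ball and equal to $1$ near $z_0$. Put
$$b=\chi h^{-\phi},\quad B=\operatorname{Op}(b),\quad\ell=\log(1/h),\quad v=BU,\quad\mathbf v=(v,\mathcal Dv),\quad\mathsf n=\|\mathbf v\|.$$

*Step 1: remainders.* If $e\in C_c^\infty(Z)$ and $\mu-\phi>r$ on $\operatorname{supp}e$, then
$$\|\operatorname{Op}(eh^{-\phi})\mathbf U\|=O(h^r).\tag{4.2}$$
To see this, split $e$ into finitely many pieces on which $\phi$ is nearly constant. Modulo $O(h^\infty)$, each resulting operator factors through a cutoff from the definition of $\mu$.

Differentiating $h^{-\phi}$ costs only powers of $\ell$. So the usual composition expansions hold to every order, and all their terms are supported in $\operatorname{supp}\chi$. By (4.2), a term of order $j$ applied to $\mathbf U$ is $O(h^{j-\gamma})$ for every $\gamma>0$. This includes compositions with $G$ and $V_{k,s}$, which are never differentiated in $x$. In particular,
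$$\mathbf v=B\mathbf U+O(h^{1/2}).$$

If $B\mathbf U=O(h^\gamma)$ for some $\gamma>0$, a local parametrix with leading symbol $h^{\phi}$ gives $\mu(z_0)\ge\phi(z_0)+\gamma/2$. This is false. We can therefore pass to a sequence $h\to0$ along which
$$h^\gamma=o(\mathsf n)\quad\text{for every }\gamma>0.\tag{4.3}$$

*Step 2: concentration.* For every smooth function $q$,
$$\operatorname{Op}(qb)\mathbf U=q(z_0)\mathbf v+o(\mathsf n).\tag{4.4}$$
Indeed, write $q-q(z_0)=q_1+q_2$, where $q_1\in C_c^\infty$ has arbitrarily small supremum and $q_2$ vanishes near $z_0$. The $q_2$ term is $o(\mathsf n)$ by (4.2), (4.3) and lower semicontinuity. The $q_1$ term equals $\operatorname{Op}(q_1)\mathbf v+O(h^{1/2})$, so its norm is at most $(C\sup|q_1|+o(1))\mathsf n$.

It follows that $\operatorname{Op}(q)\mathbf v=q(z_0)\mathbf v+o(\mathsf n)$ whenever $q$ and all its derivatives are bounded. The second identity in (4.1) and (4.4) also give
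$$hD_tv=\tau_0v+o(\mathsf n),\qquad V_{k,s}\cdot hD_xv=\sigma_{0,k}v+o(\mathsf n).\tag{4.5}$$
For any first order derivative $\partial$ we have $\partial b=\ell(\partial\phi)b+h^{-\phi}\partial\chi$. Hence
$$\operatorname{Op}(\partial b)\mathbf U=\ell\big(\partial\phi(z_0)\mathbf v+o(\mathsf n)\big).\tag{4.6}$$

*Step 3: the equation for $v$.* Let $B_1=\operatorname{Op}(\partial_{t,x}b)$. Then $[\mathcal D,B]=\frac hiB_1$ and $[\mathcal D,B^*]=\frac hiB_1^*$. Both $B$ and $B^*$ preserve the boundary condition. For a test function $v'$,
$$
\begin{aligned}
\langle G\mathcal Dv,\mathcal Dv'\rangle-\langle G\mathcal DU,\mathcal DB^*v'\rangle
={}&\langle[G,B]\mathcal DU,\mathcal Dv'\rangle\\
&+\tfrac hi\langle GB_1U,\mathcal Dv'\rangle+\tfrac hi\langle B_1\cdot G\mathcal DU,v'\rangle .
\end{aligned}
$$
The second term on the left is $O(h^\infty)\|v'\|$ by (4.1). By Step 1,
$$[G,B]\mathcal DU=-\tfrac hi\sum_k(\partial_{s_k}G)\operatorname{Op}(\partial_{\sigma_k}b)\mathcal DU+O(h^{3/2}).$$
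Put $\alpha=\partial_{t,x}\phi(z_0)$ and $\beta=\partial_\sigma\phi(z_0)$. Using (4.6), we obtain
$$
\begin{aligned}
\langle G\mathcal Dv,\mathcal Dv'\rangle=\frac{h\ell}{i}\Big(&\langle G(\alpha\otimes v),\mathcal Dv'\rangle+\langle G\mathcal Dv,\alpha\otimes v'\rangle\\
&-\langle(\beta\cdot\partial_sG)\mathcal Dv,\mathcal Dv'\rangle+o(\mathsf n)\|(v',\mathcal Dv')\|\Big),
\end{aligned}\tag{4.7}
$$
uniformly in $v'$.

Take $v'=v$. The left side is real, and so is the sum of the three main terms in the parentheses. Therefore
$$2\operatorname{Re}\langle G\mathcal Dv,\alpha\otimes v\rangle-\langle(\beta\cdot\partial_sG)\mathcal Dv,\mathcal Dv\rangle=o(\mathsf n^2).\tag{4.8}$$

Next replace $v'$ in (4.7) by $\psi(hD_t)v'$, where $\psi\in C_c^\infty$ is real and equals $1$ near $\tau_0$. This operator commutes with $G$. Step 2 gives
$$\Big|\int Q_s(v(w),v'(w))\,dw\Big|\le o(\mathsf n)\Big(\int\|v'(w)\|_h^2\,dw\Big)^{1/2}.\tag{4.9}$$

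*Step 4: extracting modes.* For $w=(t,s)$, let $m(w)=\langle\rho_sv(w),v(w)\rangle$. Let $d(w)$ be $d(v(w))$, computed at $z_0$ with $s'=s$. By (4.5), (4.9) and duality,
$$\int d(w)^2\,dw=o(\mathsf n^2).$$
By (3.2), $\|v(w)\|_h^2\le C(m(w)+d(w)^2)$. With (4.5), this shows that $\int m\,dw$ is comparable to $\mathsf n^2$.

The set where $d^2\ge\delta^2m$ contributes $o(\mathsf n^2)$ to $\int\|v(w)\|_h^2\,dw$. Off this set, $v(w)/\sqrt{m(w)}$ is a $\delta$-mode at $z_0$. So $\delta$-modes exist for every small $\delta$, and $\tau_0\ne0$.

Average the velocities of these modes with weight $m(w)$. The average $\nu_h$ lies in $\mathcal F_\delta(z_0)$. Divide (4.8) by $-2\tau_0\int m\,dw$ and use (4.5). Comparison with (3.4) gives
$$d\phi(z_0)\nu_h=o(1).$$
Thus each of the nested compact sets $\mathcal F_\delta(z_0)$ meets $\ker d\phi(z_0)$. So does their intersection. ∎

**Proposition 4.2.** *If $\mu(z_0)<\infty$, there is a trajectory through $z_0$, defined for all times, on which $\mu\le\mu(z_0)$. Consequently $\mathcal W=\overline{\{\mu<\infty\}}\subset Z$ is a union of trajectories defined for all times.*

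*Proof.* We use the proximal aiming argument of control theory [CLSW, Chapter 4].

As $\kappa\to0$, minimizers of $\mu+|\cdot-z_0|^2/2\kappa$ on a compact neighborhood of $z_0$ tend to $z_0$. By Lemma 4.1 and the closed graph, $\mathcal F(z_0)\ne\emptyset$. Hence $\mathcal F\neq\emptyset$ and $\tau\ne0$ on all of $\mathcal W$.

Fix $T>0$. Let
$$K=\{|z-z_0|\le R,\ |\tau-\tau_0|\le|\tau_0|/2\},$$
where $R>CT+1$ and $C$ bounds the velocities for these values of $\tau$. Put
$$\mu_\kappa(z)=\min_{z'\in K}\Big(\mu(z')+\frac{|z-z'|^2}{2\kappa}\Big).$$
Given $z_i$, choose a minimizer $z_i'$. If it is interior to $K$, Lemma 4.1 gives $\nu_i\in\mathcal F(z_i')$ orthogonal to $z_i-z_i'$. Set $z_{i+1}=z_i+\kappa^2\nu_i$. By orthogonality,
$$\mu_\kappa(z_{i+1})\le\mu_\kappa(z_i)+C^2\kappa^3/2 .$$
For $i\le T/\kappa^2$, induction gives
$$\mu_\kappa(z_i)\le\mu(z_0)+O(\kappa),\qquad|z_i-z_i'|=O(\sqrt\kappa).$$
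The coordinate $\tau$ is constant along the $z_i$, so the minimizers are indeed interior for small $\kappa$.

A subsequence of these polygons converges uniformly. The limit is a trajectory, by convexity and the closed graph. Lower semicontinuity gives $\mu\le\mu(z_0)$ on it. Steps $-\kappa^2\nu_i$ give the backward half. Finally, the Arzelà–Ascoli theorem lets us send $T\to\infty$ and pass to the closure $\mathcal W$. ∎

## 5. Proofs of Theorem 3.1 and Theorem B

### 5.1 The meaning of $\mathcal W$

Rescaling $h$ shows that $\mathcal W$ is conic in $(\tau,\sigma)$.

**Lemma 5.1.**

*(i) $(t_0,x_0)\in\operatorname{sing}u$ if and only if $\mathcal W$ contains a point $(x_0,t_0,0,\tau,\sigma)$.*

*(ii) Suppose that $x_0\in\mathcal R$, that the $V_k(x_0)$ span $\mathbb R^n$, and that $\sigma_k=\xi\cdot V_k(x_0)$. Then this point is in $\mathcal W$ if and only if $(t_0,x_0,\tau,\xi)\in WF(u)$.*

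*Proof.* (i) If $u$ is locally smooth in $t$ with values in $H^1$, so is $U$ for small $s$. Then $\mu=\infty$ at all nearby points with $\tau\ne0$, and $\mathcal W$ has no points with $\tau=0$.

Conversely, suppose that $\mathcal W$ has no point over $(x_0,t_0,0)$. By compactness, $\mathbf U$ is microlocally $O(h^\infty)$ on a fixed neighborhood of that point times the annulus $\frac12\le|(\tau,\sigma)|\le2$. A dyadic decomposition shows that $U$ is locally smooth in $(t,s)$ with values in $H^1$. Restrict to $s=0$.

(ii) For $x$ near $x_0$, the maps $\pi_x(t,s)=(t,\Phi_sx)$ are submersions near $(t_0,0)$. They depend continuously on $x$ in the $C^\infty$ topology. Moreover,
$$U(\cdot,x)=\pi_x^*u,\qquad D_xU(\cdot,x)=(\Phi_s')^T\pi_x^*(D_xu).$$
After a change of the variables $s$, uniformly smooth in $x$, each $\pi_x$ is a coordinate projection. For a projection, the pullback is microlocally $O(h^\infty)$ at a pulled back covector exactly when the original function is so at the original covector. The estimates in both directions, including those for the change of variables, are uniform in $x$. Integrating their squares in $x$ proves the claim. ∎

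### 5.2 Proof of Theorem 3.1

*(a)* For each finite set of symmetry fields, apply Proposition 4.2 and Lemma 5.1 to the motion (3.1). We obtain a trajectory in $\mathcal W$ over $(t_0,x_0)$, with $s=0$ and $|\tau|=1$. Choose $\xi(t)$ by (3.3). If $x_0\in\mathcal R$ and the fields span there, Lemma 5.1(ii) lets us prescribe the initial covector.

The bounds on $\xi$ and $\dot x$ do not depend on the finite set. By (3.4), neither does the Lipschitz constant of $\xi\cdot V(x)$ for a fixed generator $V$.

Order the finite sets by inclusion. By the theorems of Tychonoff and Arzelà–Ascoli, there is a subnet along which $\tau$ is constant, $x$ converges locally uniformly, and $\xi$ converges pointwise. Each $\xi\cdot V(x)$ then converges locally uniformly, so the limit is a ray. Since $\operatorname{sing}u$ and $WF(u)$ are closed, Lemma 5.1 gives (a).

*(b)* Near $x\in\mathcal R$, use symmetry fields equal to $\partial_1,\dots,\partial_n$. Put $M=\sum a^{jk}\xi_j\xi_k-\rho$. A mode sequence satisfies $hDv-\xi v\to0$. Testing $Q$ with $v'=M(x,\xi)v$ gives $M(x,\xi)v\to0$. In particular, $1$ is an eigenvalue of $\rho^{-1}\sum a^{jk}\xi_j\xi_k$.

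By (3.4), the limit velocity is
$$(\dot x,\dot\xi)=\tfrac\tau2\lim\big(-\langle\partial_\xi M\,v,v\rangle,\ \langle\partial_xM\,v,v\rangle\big).$$
If the eigenvalue $p$ has constant multiplicity, differentiating the eigenvalue equation gives $\langle dM\,e,e\rangle=dp\,\langle\rho e,e\rangle$ for $e\in\ker M$. Hence the velocity is $-\frac\tau2H_p$.

*(c)* Let $V$ be a generator or a symmetry field. Both $\xi(t)\cdot V(x(t))$ and $V(x(t))$ are Lipschitz, and $\xi$ is bounded. Therefore $(\xi(t)-\xi(t_1))\cdot V(x(t_1))=O(|t-t_1|)$. ∎

### 5.3 Proof of Theorem B

First, every motion for $f$ is a motion for $f_\varepsilon$, uniformly in $\varepsilon$. With $r=r_\varepsilon$,
$$f_\varepsilon(\Phi_sx)=\int r^{-n}\varphi\Big(\frac{\Phi_sx-\Phi_sy}{r}\Big)f(\Phi_sy)J_s(y)\,dy .$$
We have $|\Phi_sx-\Phi_sy|\ge c|x-y|$ and $|\partial_s^\alpha(\Phi_sx-\Phi_sy)|\le C_\alpha|x-y|$. So every $s$-derivative of the integrand is bounded by $C r^{-n}(1+|x-y|/r)^{-n-1}$. This proves the uniformity.

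For $0<\kappa<1$, Section 4 therefore applies on the index set
$$\mathcal I_\kappa=\{(\varepsilon,h):\varepsilon^{1/\kappa}\le h\le\varepsilon^\kappa\}.$$
It gives a set $\mathcal W_\kappa$. The set $\mathcal W=\overline{\bigcup_\kappa\mathcal W_\kappa}$ is conic and is again a union of trajectories.

Fix a microlocal cutoff $E_h$ supported away from zero frequency. We claim that $E_h\mathbf U_\varepsilon=O(h^\infty)$ on every $\mathcal I_\kappa$ if and only if there is $M$ such that, for every $l$,
$$\|E_h\mathbf U_\varepsilon\|\le C_l\varepsilon^{-M}h^l\qquad(0<h\le1,\ \varepsilon<\varepsilon_l).\tag{5.1}$$
Clearly (5.1) implies the first condition.

For the converse, moderateness gives $\|E_h\mathbf U_\varepsilon\|\le C_j\varepsilon^{-M_j}h^j$ for every $j$. Given $l$, choose $\kappa$ with $1/\kappa\ge\max(2,l,M_{l+1})$. For $h\ge\varepsilon^\kappa$ use $j=0$. For $h\le\varepsilon^{1/\kappa}$ use $j=l+1$. In between, use the hypothesis. This gives (5.1) with $M=M_0+1$.

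The same equivalence holds for cutoffs applied to $u_\varepsilon$. There (5.1) is the dyadic form of the definition of $WF_g$. Hence Lemma 5.1 holds with the generalized notions of singularity. Section 5.2 now applies unchanged. For (b), note that $f_\varepsilon\to f$ in $C^1_{\rm loc}(\mathcal R)$. ∎

## 6. The rays in particular geometries

We return to fixed coefficients. Assume in this section that $f$ takes finitely many values, so that the materials are smooth up to the interfaces.

Call the medium **conic along $S$** near $x_0\in S$ if there are smooth coordinates $(y,z)$, with $S=\{y=0\}$, in which $f$ depends only on $y$ and is homogeneous of degree zero. Call it **polyhedral** if, in addition, $f$ is constant on each open cell cut out by finitely many linear hyperplanes in $y$. Smooth interfaces, wedges and flat multiple junctions are examples, as are their diffeomorphic images.

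**Proposition 6.1.** *Fix finitely many symmetry fields $W_j$, and consider the observables $x$ and $\xi\cdot W_j(x)$.*

*(i) Scalar obstacles. Let $N=1$, let $f=1_\Omega$, and let $a$ be real. At almost every time, the derivative of the observables along a ray is a convex combination of their derivatives under $-\frac\tau2H_p$ at points $(x,\xi')$. These points satisfy $p(x,\xi')=1$ and $\xi'|_E=\xi|_E$.*

*(ii) Conic vertices. Let $N$ be arbitrary, and let the medium be conic along $\{x_0\}$. Then a ray meets $x_0$ only at isolated times.*

*(iii) Acoustic junctions. Let $N=1$ and $a=\alpha(x)I$, and let the medium be polyhedral along $S$. Let $p_i$ be the symbols of the adjacent materials, and let $\zeta$ be the orthogonal projection of $\xi$ to $TS$. A time at which $x\in S$ and all $p_i(x,\zeta)\ne1$ is isolated among the times in $S$. At almost every time in $S$, the derivative of the observables is a convex combination of their derivatives under the fields $-\frac\tau2H_{p_i}(x,\zeta)$ with $p_i(x,\zeta)=1$.*

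*(iv) Planar cusps. In (i), let $n=2$ and let $\Omega$ be globally subanalytic. There is a motion whose rays meet the singular points of $\partial\Omega$, including cusps, only at isolated times.*

*Proof.* For a generator $V$, write $\sigma_V=\xi\cdot V$, and let $Va,V\rho$ be the piecewise derivatives. Differentiating $a_s$ and $\rho_s$ in (3.4), with $|\tau|=1$, gives the limit velocity
$$
\begin{aligned}
2\tau\dot\sigma_V=\lim\Big[&\int(\operatorname{div}V)\big(a\,hDv\cdot\overline{hDv}-\rho v\cdot\bar v\big)-2\operatorname{Re}\langle a\,hDv,(V')^ThDv\rangle\\
&+\langle(Va)hDv,hDv\rangle-\langle(V\rho)v,v\rangle\Big].
\end{aligned}\tag{6.1}
$$
If $\operatorname{div}V$ is continuous, the first integral tends to zero, because $Q(v,v)\to0$ and the supports shrink to a point.

We will use one consequence of the closed graph. If $-\tau\dot\sigma_V>0$ on all of $\mathcal F(z(t_1))$, then $\sigma_V$ is strictly monotone near $t_1$. The ray then meets $\{V=0\}$ at most once near $t_1$.

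(i) Enlarge the list of fields so that the generators span $E$. Along a mode sequence, let $\Gamma$ be a limit of $\rho(x)$ times the real part of the Gram matrix of $(v,hD_1v,\dots,hD_nv)$. Then $\Gamma\ge0$ and $\Gamma_{00}=1$, and $\Gamma$ annihilates $(-\sigma_V,V(x))$ for every generator $V$.

Write $\Gamma=\sum e^i\otimes e^i$, and put $q(e_0,e')=a(x)e'\cdot e'-\rho(x)e_0^2$. Since $Q(v,v)\to0$, we have $\sum q(e^i)=0$. If two terms have opposite signs, a rotation of that pair makes one of them zero without changing $\Gamma$, as in [SZ]. Repeating this, we may assume that all $q(e^i)=0$.

The nonzero vectors then have the form $e^i=\pm\sqrt{m_i}\,(1,\xi^i)$, where $\sum m_i=1$, $p(x,\xi^i)=1$ and $\xi^i|_E=\xi|_E$. Substitution in (3.4) and (6.1) gives the stated convex combination.

(ii) Let $Y$ be a cutoff of $y\cdot\partial_y$. It is a symmetry field with $Y(x_0)=0$ and $Y'(x_0)=I$. By (6.1),
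$$-\tau\dot\sigma_Y=\lim\langle a\,hDv,hDv\rangle=1 .$$
The monotonicity observation applies.

(iii) Replace $z$ by $z+L(z)y$ so that the $y$-directions are orthogonal to $S$ along $S$. Take $Y$ as in (ii). On $S$, the matrix $Y'$ is the orthogonal projection $\Pi$ onto the normal space. Thus
$$-\tau\dot\sigma_Y=\lim\int\alpha|\Pi\,hDv|^2\ge0 .$$
Include cutoffs of the fields $\partial_{z_j}$ among the generators. Consider a mode sequence for which this limit is zero. Then $hDv-\zeta v\to0$, and hence $h\nabla|v|\to0$, in $L^2$.

Each open cell $X_i\subset\Omega$ is locally a Lipschitz domain. The trace inequality gives
$$\int_{X_i\cap\{\operatorname{dist}(\cdot,\partial X_i)<h\}}|v|^2\le C\big(h\|v\|^2+\|v\|\,\|h\nabla|v|\|\big)\to0 .$$
Test $Q$ with $v'=\min(1,\operatorname{dist}(\cdot,X_i^c)/h)\,v$. This yields
$$(p_i(x,\zeta)-1)m_i=0,\qquad m_i=\lim\int_{X_i}\rho|v|^2,\qquad\sum m_i=1 .$$
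By (3.4) and (6.1), the limit velocity acts on the observables as $-\frac\tau2\sum m_iH_{p_i}(x,\zeta)$.

If all $p_i(x,\zeta)\ne1$, no such sequence exists. Then $\sigma_Y$ is strictly monotone, which proves the first assertion. For the second, $\sigma_Y$ vanishes at all times in $S$, so its derivative vanishes at almost all of them. Only the sequences just described can then contribute to the velocity.

(iv) Take a singular boundary point as origin, with linear coordinates in which $a(0)=I$. If it is an isolated boundary point, use (ii). Otherwise the nearby boundary consists of finitely many arcs $\vartheta=\vartheta_j(r)$ in polar coordinates, given by convergent Puiseux series. The angular gaps between consecutive arcs satisfy $\Delta_j(r)\sim c_jr^{\beta_j}$ with $\beta_j\ge0$.

Let $\chi$ be a cutoff equal to $1$ near $0$. On the $j$th sector define $\Phi_s(r,\vartheta)=(R,\Theta)$ by
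$$R=e^{s\chi(r)}r,\qquad\Theta=\vartheta_j(R)+(\vartheta-\vartheta_j(r))\frac{\Delta_j(R)}{\Delta_j(r)} .$$
For $k\ge1$, the functions $(r\partial_r)^k\vartheta_j$ and $(r\partial_r)^k\log\Delta_j$ are bounded. So this is a motion. Do this at each of the finitely many singular points.

On the $j$th sector $X_j$, the generator satisfies $Y'=I+\beta_j\,e_\vartheta\otimes e_\vartheta+o(1)$ as $r\to0$. The sectors in $\Omega$ are its local components, so $1_{X_j}v\in\mathcal H$. Testing $Q$ with these functions removes the divergence term in (6.1), sector by sector. We get
$$-\tau\dot\sigma_Y=\lim\Big(\|hDv\|^2+\sum_j\beta_j\int_{X_j}|e_\vartheta\cdot hDv|^2\Big)\ge1 .$$
The monotonicity observation finishes the proof. ∎

## 7. Proof of Theorem D

Use polar coordinates $(r_1,\theta_1)$ and $(r_2,\theta_2)$ on $\mathbb R^2\times\mathbb R^2$. For small $\eta>0$, define $a$ by the quadratic form
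$$|\nabla v|^2-2\beta\operatorname{Re}\frac{\partial_{\theta_1}v\,\overline{\partial_{\theta_2}v}}{r_1r_2},\qquad\beta(r_1,r_2)=(1-\eta)\frac{2r_1^3r_2}{r_1^6+r_2^2}.$$
Since $0\le\beta\le1-\eta$, the matrix $a$ is bounded and uniformly positive. Its Cartesian entries are rational, with denominator $r_1^6+r_2^2$. Let $\mathcal L=-\operatorname{div}a\nabla$.

For an integer $k$, consider functions $e^{i(k^3\theta_1+k\theta_2)}\psi(R,S)$, where $R=kr_1$ and $S=k^3r_2$. On these functions $k^{-8}\mathcal L$ acts as
$$-k^{-6}\Delta_R-k^{-2}\Delta_S+W,\qquad W=\Big(\frac1R-\frac1S\Big)^2+\frac{2(1-\beta(R,S))}{RS}.$$
Here $\Delta_R,\Delta_S$ are the planar radial Laplacians.

When $\eta=0$, the function $W\ge0$ vanishes only at $(1,1)$. Let $B$ be the disc of radius $1/2$ about that point. Fix $\eta>0$ so small that
$$\min_{\partial B}W>\min_{\overline B}W>0 .$$

Let $\psi_k$ be the normalized Dirichlet ground state on $B$, for the measure $RS\,dR\,dS$. Its eigenvalue $E_k$ tends to $\min_{\overline B}W$. For large $k$ we therefore have $W-E_k\ge c>0$ on a fixed collar of $\partial B$. For $\chi$ supported in this collar, testing the equation with $\chi^2\psi_k$ gives
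$$c\|\chi\psi_k\|^2+k^{-6}\|\nabla(\chi\psi_k)\|^2\le Ck^{-2}\|\psi_k\|^2_{L^2(\operatorname{supp}\nabla\chi)} .$$
Iterating with nested cutoffs shows that $\psi_k=O(k^{-\infty})$ in $H^1$ on a smaller collar.

Cut off $\psi_k$ there, restore the angular factor and normalize. We obtain $w_k\in C_c^\infty(\mathbb R^4\setminus0)$, supported in $|x|\le C/k$, such that
$$\|w_k\|=1,\qquad\|(\mathcal L-\lambda_k^2)w_k\|=O(k^{-\infty}),\qquad\lambda_k=k^4\sqrt{E_k}.$$
The $w_k$ are orthogonal, since their angular frequencies differ. Also $\|w_k\|_{H^1}=O(k^4)$. Put
$$\tilde u=\sum_{k\ge k_0}k^{-6}e^{i\lambda_kt}w_k .$$
The series converges in the energy norm and is locally finite away from $x=0$.

Since $k^{-6}\lambda_k^2\to\infty$, pairing with $w_k$ shows that $\tilde u\notin C^2(I;L^2(O))$ for every open interval $I$ and every neighborhood $O$ of $0$. Hence $\operatorname{sing}\tilde u=\mathbb R\times\{0\}$.

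Finally, $g=(\partial_t^2+\mathcal L)\tilde u$ belongs to $C^\infty(\mathbb R;L^2)$. Split it smoothly into a part supported in $t\ge-1$ and a part supported in $t\le1$. Solve the wave equation forward for the first part and backward for the second. By Duhamel's formula, the sum $u_1$ of these solutions lies in $C^\infty(\mathbb R;H^1)$. Then $u=\tilde u-u_1$ is the required solution. ∎
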